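\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remar}[equation]{Remark}
\newenvironment{remark}{\begin{remar}\rm}{\end{remar}}
\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\eop}{\nopagebreak\hspace*{\fill}$\diamond$\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\CA}{{\cal A}}
\newcommand{\CB}{{\cal B}}
\newcommand{\CG}{{\cal G}}
\newcommand{\CR}{{\cal R}}
\newcommand{\ch}{\mathsf c}
\newcommand{\Aut}{\sharp\mathrm{Aut}}

\begin{document}

\title{Splitting formulae in all degrees for the Kontsevich-Kuperberg-Thurston invariant,\\ and its equality with the LMO invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
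\maketitle

\begin{abstract}
Lescop computed the alternating sum of the degree $n$ part of the Kontsevich-Kuperberg-Thurston invariant $Z$ over $k$ Lagrangian-preserving replacements when $k\geq 2n$. We compute it for all $k$ and $n$.

The formula follows from a stronger result: $Z$ is equal to the Le-Murakami-Ohtsuki invariant, for every framed link in every rational homology $3$-sphere. The proof has two parts. We show that the Bott-Taubes anomaly vanishes in all degrees greater than one, and we prove an exact Dehn surgery formula for configuration space integrals.

\medskip\noindent{\bf Keywords:} rational homology spheres, configuration space integrals, LMO invariant, Kontsevich integral, anomaly, surgery formulae\\
{\bf A.M.S. subject classification:} 57K16, 57K31, 55R80
\end{abstract}

\tableofcontents

\section{Introduction}

Two universal finite type invariants of rational homology $3$-spheres take their values in the algebra $\CA(\emptyset)$ of Jacobi diagrams. The invariant $Z_{LMO}$ of Le, Murakami and Ohtsuki \cite{lmo} is computed from the Kontsevich integral of a surgery link. The invariant $Z=Z_{KKT}$, proposed by Kontsevich and constructed by Kuperberg and Thurston \cite{kt,lesconst}, is a series of configuration space integrals. It is the perturbative expansion of Chern-Simons theory at the trivial connection.

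In \cite{lessplit}, Lescop considered a family $D$ of $k$ disjoint Lagrangian-preserving replacements of rational homology handlebodies. She computed the associated alternating sum $Z_n(D)$ for $k\geq 2n$, and later extended the result to tangles \cite[Theorem 18.5]{book}. Massuyeau \cite{mas} proved the same formulae for $Z_{LMO}$. Moussard \cite{mou} deduced that $Z$ and $Z_{LMO}$ distinguish the same rational homology spheres, once the order of $H_1$ is fixed. These formulae describe only the leading term of $Z(D)$. To our knowledge, no general formula was available for $k<2n$, and the question whether $Z=Z_{LMO}$, raised in \cite{lessplit,mas}, was open.

The corresponding question for links in $S^3$ was also open. Poirier \cite{poi} reduced it to the vanishing in degrees $n\geq2$ of the anomaly $\alpha$ of Bott, Taubes, Altschuler and Freidel; see also \cite{lesuniq}. That vanishing was known for even $n$ and for $n=3,5$. Costello, Francis and Gwilliam \cite{cfg} recently related Chern-Simons observables to the Reshetikhin-Turaev link invariants of a given Lie algebra, by means of factorization homology.

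In this article, we prove that $\alpha_n=0$ for all $n\geq2$ (Theorem~\ref{thanom}) and that $Z=Z_{LMO}$ for all framed links in all rational homology spheres (Theorem~\ref{thmain}). Together with the LMO functor of Cheptea, Habiro and Massuyeau \cite{chm}, this gives the splitting formulae with no restriction on $k$ and $n$ (Theorem~\ref{thsplit}).

Section~\ref{secsketch} reduces these results to the vanishing of the anomaly and to a surgery formula. The anomaly is computed in Section~\ref{secanom}, with the Gaussian Thom forms of Mathai and Quillen \cite{mq}. The mechanism is the vanishing of the Pontryagin forms of a flat bundle with an arbitrary metric (see \cite{bil}). Related arguments appear in the non-renormalization theorems of \cite{bg,bh,ww}, and in the equivariant computations of Khoroshkin and Willwacher \cite{kw} for graphs without univalent vertices.

The surgery formula is proved in Sections~\ref{secprel} to~\ref{secobs}. As in \cite{kt,lessplit}, we choose forms before and after the surgery that are explicitly related away from it. To control all degrees, we use a diagrammatic version of the Batalin-Vilkovisky formalism. The effective action, its master equation and the complex of observables are ideas from \cite{cm,iac,cos,cg}. We prove what we need about them.

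\section{Statement of the main results}

\subsection{Jacobi diagrams}

Our diagrams have oriented trivalent vertices, and univalent vertices on an oriented one-manifold, the {\em support}. They may also have {\em legs}, which are free ends of edges and are either coloured or numbered. Legs are not counted as vertices. Closed components are allowed. Diagrams are taken over $\RR$, modulo AS, IHX and STU.

The {\em order} of a diagram is its number of vertices. A diagram without legs of order $2n$ has {\em degree} $n$. A series is {\em tame} if it has finitely many terms in each order, and {\em normalised} if it is tame and its order zero part is the empty diagram. We write $\CB$ for the space of tame series with empty support whose legs all have the same colour $x$.

The strut with ends coloured $x$ and $y$ is written $xy$, and products are disjoint unions. For $f\in\CB$, the operator $f(\partial_x)$ glues all the legs of $f$ to some $x$-legs, in all ways. The pairing $\langle\,,\rangle$ glues all the legs of the specified colours, in all ways. It is additive for the order. {\em A circle without vertices is set equal to zero.}

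Let $\chi$ be the symmetrisation isomorphism from diagrams with $x$-legs to diagrams on an interval. If the interval is closed into a circle, $\chi^{-1}$ is defined up to link relations \cite[II, Section 5.2]{aar}. The map $\langle f,\cdot\rangle_x$ kills these relations, by AS and IHX. So $\langle f,\chi^{-1}(\cdot)\rangle_x$ is well defined on diagrams on a circle. We write $\ch$ for the single chord on an interval, and $\sharp$ for insertion in a component of the support.

\subsection{The invariant $Z$}

We follow \cite{lesconst} and \cite[Chapters 7--10]{book}. Let $M$ be a rational homology sphere with a point $\infty$. Let $C_1(M)$ and $C_2(M)$ be the compactified configuration spaces of one and two points in $M\setminus\infty$. A form is {\em antisymmetric} if the exchange of the two points changes its sign. Let $\omega_{S^2}$ be the homogeneous form of area one.

A parallelisation $\tau$ of $M\setminus\infty$, standard near $\infty$, defines an integer $p_1(\tau)$ and a map $p_\tau:\partial C_2(M)\to S^2$. A $2$-form $\omega$ on $C_2(M)$ is {\em fundamental} for $\tau$ if it is closed, antisymmetric, and restricts to $p_\tau^*\omega_{S^2}$ on the boundary. Such forms exist, and they compute linking numbers. For a link $L\subset M\setminus\infty$, set
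\[
Z(\omega;L)=\sum_\Gamma\frac{[\Gamma]}{\Aut(\Gamma)}\int_{C(L;\Gamma)}\bigwedge_{e}p_e^*\omega .
\]
Here $\Gamma$ runs over the diagrams with support $L$ without legs or loops, $C(L;\Gamma)$ is the compactified space of configurations of the vertices, and $p_e$ records the two ends of the edge $e$.

Let $\Gamma$ be a connected diagram on $\RR$ with at least one univalent vertex. For $v\in S^2$, consider the injections of its vertices in $\RR^3$ that put the univalent ones on $\RR v$ in the given order, modulo dilations and translations along $v$. Let $Q(\Gamma)$ be the union over $v$ of these spaces, and let $p_e:Q(\Gamma)\to S^2$ be the direction of $e$. The {\em anomaly} is
\begin{equation}\label{eqalpha}
\alpha=\frac12\sum_\Gamma\frac{[\Gamma]}{\Aut(\Gamma)}\int_{Q(\Gamma)}\bigwedge_ep_e^*\omega_{S^2}.
\end{equation}
Its degree one part is $\ch/2$. We use two known results.

\begin{theorem}[\cite{kt,lesconst}, {\cite[Chapter 7]{book}}]\label{thinv}
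There is a constant $\xi\in\CA(\emptyset)$, without degree zero part, with the following property. Let $L=(L_j)$ be a framed link in $M$ with parallels $L_j^\parallel$, and set $I_j(\omega)=\int_{L_j^2\setminus\mathrm{diag}}\omega$. Then
\[
Z(M,L)=\exp\Big(\frac{p_1(\tau)}4\xi\Big)\prod_j\Big(\exp\big((\mathrm{lk}(L_j,L_j^\parallel)-I_j(\omega))\alpha\big)\,\sharp_j\Big)Z(\omega;L)
\]
depends only on the diffeomorphism class of $(M,L)$. For empty $L$, it is $Z_{KKT}(M)$.
\end{theorem}

Let $\hat Z$ be the Kontsevich integral of framed links, and let $\nu$ be its value on the zero-framed unknot.

\begin{theorem}[\cite{poi}, \cite{lesuniq}]\label{thpoi}
If $\alpha=\ch/2$, then $Z(S^3,L)=\hat Z(L)$ for every framed link $L$.
\end{theorem}

\subsection{The LMO invariant}

For an invertible symmetric matrix $\Lambda$ and a tame series $Y$ with legs coloured $x_1,\dots,x_k$, the formal Gaussian integral is
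\[
\int e^{x\Lambda x/2}\,Y\,dx=\big\langle e^{-x\Lambda^{-1}x/2},Y\big\rangle_x,\qquad x\Lambda x=\sum_{i,j}\Lambda_{ij}x_ix_j .
\]
Let $J\cup L$ be a framed link in $S^3$. Assume that the linking matrix of $J$ is invertible, with $\sigma_+$ positive and $\sigma_-$ negative eigenvalues, and set $\sigma(J)=\sigma_+-\sigma_-$. Let $S^3_J$ be the result of surgery on $J$. Then
\begin{equation}\label{eqlmo}
Z_{LMO}(S^3_J,L)=Z_+^{-\sigma_+}Z_-^{-\sigma_-}\int\chi^{-1}\big(\nu^{\otimes J}\sharp\hat Z(J\cup L)\big)\,dx .
\end{equation}
Here $\chi^{-1}$ is applied to the components of $J$, and $Z_\pm$ is the integral for the $(\pm1)$-framed unknot. This is an invariant of the pair $(S^3_J,L)$, which equals $\hat Z$ for links in $S^3$ \cite{aar,bl}, \cite[Section 3.5]{chm}. For empty $L$, it is the invariant $\hat\Omega$ of \cite{lmo}.

\subsection{Generalised clovers}\label{subclover}

The Lagrangian of a rational homology handlebody $A$ is the kernel of $H_1(\partial A;\QQ)\to H_1(A;\QQ)$. As in \cite{lessplit}, a {\em rational generalised clover} $D=(M;k;(A^i);(B^i))$ consists of $k$ disjoint rational homology handlebodies $A^i$ in a rational homology sphere $M$, and of rational homology handlebodies $B^i$ with the same boundaries and the same Lagrangians. For $I\subseteq\{1,\dots,k\}$, the manifold $M_I$ is obtained by putting $B^i$ in the place of $A^i$ for $i\in I$. Set
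\[
Z_n(D)=\sum_I(-1)^{\sharp I}Z_n(M_I),
\]
where $Z_n$ is the degree $n$ part of $Z$.

Assume $k\geq1$. Identify each $\partial A^i$ with a standard surface of genus $g_i$, so that the meridians span the Lagrangian. Join the $A^i$ in a row by $k-1$ solid tubes, and let $E$ be the exterior of the result. In the terminology of \cite[Section 2]{mas}, $A^i$ and $B^i$ are $\QQ$-Lagrangian cobordisms from $g_i$ to $0$, and $E$ is one from $0$ to $\sum g_i$. Fix compatible parenthesisations.

The LMO functor $\tilde Z$ of \cite{chm} associates series of diagrams with these cobordisms. The series $\tilde Z(A^i)$ and $\tilde Z(B^i)$ are normalised, have no struts, and have legs in $g_i$ colours attached to the index $i$. The series $\tilde Z(E)$ has legs in all these colours. Write $\tilde Z_{[m]}$ for the part of order $m$.

\subsection{Statement of the theorems}

\begin{theorem}\label{thsplit}
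For every $n\geq 0$ and every rational generalised clover $D$ of degree $k\geq1$,
\[
Z_n(D)=\sum_{\substack{m_0+m_1+\dots+m_k=2n\\ m_0\geq0,\ m_1,\dots,m_k\geq1}}
\Big\langle\tilde Z_{[m_0]}(E),\ \prod_{i=1}^k\big(\tilde Z_{[m_i]}(A^i)-\tilde Z_{[m_i]}(B^i)\big)\Big\rangle .
\]
\end{theorem}

For $k>2n$, the sum is empty. For $k=2n$, it has one term, which Massuyeau \cite{mas} identified with the contraction of triple intersection forms by linking numbers. These two cases form the main theorem of \cite{lessplit}. The cases $k<2n$ are new. They follow from the next result.

\begin{theorem}\label{thmain}
For every rational homology sphere $M$ and every framed link $L\subset M$, possibly empty,
\[
Z(M,L)=Z_{LMO}(M,L).
\]
\end{theorem}

In particular, the rational surgery formula of Bar-Natan and Lawrence \cite{bl} and their values for lens spaces and Seifert spaces hold for $Z$. The first step of the proof is the case $M=S^3$.

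\begin{theorem}\label{thanom}
The anomaly vanishes in all degrees $n\geq2$. Hence $Z(S^3,L)=\hat Z(L)$ for every framed link $L$.
\end{theorem}

\section{Sketch of the proof of Theorems~\ref{thsplit} and \ref{thmain}}\label{secsketch}

A framed link $J=(J_1,\dots,J_k)$ in $S^3$ is {\em even} if all its framings are even and its linking matrix is invertible. Every rational homology sphere is obtained by surgery on an even link \cite{kap}.

Let $J^-$ be $J$ with all its framings decreased by one, and let $\Lambda$ be the linking matrix of $J^-$. Thus $1+\Lambda$ is invertible. For a framed link $L$ disjoint from $J$, cut the components of $J$ open and fix a group-like lift of $\hat Z(J^-\cup L)$. Applying $\chi^{-1}$ to these components gives a series $T_{J,L}$, which is the product of $e^{x\Lambda x/2}$ and a tame series. For a normalised $F\in\CB$, set
\[
\CG_F(J,L)=\int\prod_{i=1}^k\Big(e^{x_i^2/2}F(x_i)\Big)\,T_{J,L}\,dx .
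\]
The following surgery formula is the main step. It is proved in Sections~\ref{secprel} to~\ref{secobs}, using Theorem~\ref{thanom}.

\begin{proposition}\label{propkey}
There exist normalised elements $F\in\CB$ and $\kappa\in\CA(\emptyset)$ such that, for every even link $J$ and every framed link $L$ disjoint from $J$,
\[
Z(S^3_J,L)=\kappa^{\sigma(J)}\,\CG_F(J,L).
\]
\end{proposition}

We shall not have to compute $F$ or $\kappa$. By a {\em normalised operator} we mean a normalised series of diagrams whose legs are coloured $x$ or $\partial_x$. It acts by gluing its $\partial_x$-legs to $x$-legs of its argument.

\begin{lemma}\label{lemparts}
For every normalised operator ${\cal D}$, there is a normalised $F\in\CB$ such that, for all $(J,L)$,
\[
\int\prod_i\Big(e^{x_i^2/2}\,{\cal D}_{x_i}\Big)T_{J,L}\,dx=\CG_F(J,L).
\]
\end{lemma}
\bp
Formal Gaussian integration allows integration by parts. Indeed, for an invertible symmetric matrix $A$, the derivative $\partial_{x_i}$ of $e^{xAx/2}Y$ is $e^{xAx/2}((Ax)_i+\partial_{x_i})Y$, and gluing the leg $(Ax)_i$ by $-A^{-1}$ gives $-\partial_{x_i}Y$. Move all the derivatives away from $T_{J,L}$. This gives the formula with $F=e^{-x^2/2}{\cal D}^*(e^{x^2/2})$, where ${\cal D}^*$ is the formal adjoint.
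\eop

\begin{lemma}\label{lemlmo}
Proposition~\ref{propkey} holds for $Z_{LMO}$, with some normalised $F_0$ and $\kappa_0$.
\end{lemma}
\bp
The series $\nu^{\otimes J}\sharp\hat Z(J\cup L)$ is obtained from $\hat Z(J^-\cup L)$ by inserting $\nu e^{\ch/2}$ on each component of $J$. This element is group-like, so it equals $\chi(a)$, where $a$ is the product of $e^{x^2/2}$ and a normalised series. Let $B(x;y,z)$ be the series of trees, with root coloured $x$, that represents the terms of length at least two in the Baker-Campbell-Hausdorff series. By \cite[II, Section 5]{aar},
\[
\chi^{-1}\big(\chi(a)\chi(T)\big)=e^{B(x;\partial_y,\partial_z)}\,a(y)\,T(z)\big|_{y=z=x}.
\]
The series $B$ is tame and has no part of order zero. So the right-hand side is $e^{x^2/2}{\cal D}T$ for a normalised operator ${\cal D}$, and Lemma~\ref{lemparts} applies. Finally,
\[
Z_+^{-\sigma_+}Z_-^{-\sigma_-}=(Z_+Z_-)^{-k/2}(Z_-/Z_+)^{\sigma(J)/2}.
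\]
Absorb $(Z_+Z_-)^{-1/2}$ into $F_0$, and set $\kappa_0=(Z_-/Z_+)^{1/2}$.
\eop

\noindent{\sc Proof of Theorem~\ref{thmain}:}
Let $J$ be the zero-framed positive Hopf link, and let $L$ be a zero-framed meridian of $J_1$. Then $\sigma(J)=0$ and $S^3_J=S^3$. By Theorem~\ref{thanom}, the two invariants agree on $(S^3_J,L)$. Hence $\CG_F(J,L)=\CG_{F_0}(J,L)$.

Suppose that $F\neq F_0$. Let $f$ be the part of $F-F_0$ of lowest order $m$. Apply $\chi^{-1}$ to $L$, with colour $y$. There is no ambiguity, since $\chi$ is an isomorphism for a single circle. The part of order $m$ of $\CG_F(J,L)-\CG_{F_0}(J,L)$ is then
\[
\int\big(f(x_1)+f(x_2)\big)e^{x_1x_2+x_1y}\,dx=f(0)+f(-y).
\]
Its vanishing forces $f=0$, a contradiction. So $F=F_0$, and
\[
Z(S^3_J,L)=(\kappa/\kappa_0)^{\sigma(J)}Z_{LMO}(S^3_J,L)
\]
for every even $J$ and every $L$. Now $\RR P^3$ is obtained by surgery on the unknot with framing $2$, and also with framing $-2$. Therefore $(\kappa/\kappa_0)^2=1$. As both series are normalised, $\kappa=\kappa_0$.
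\eop

\noindent{\sc Proof of Theorem~\ref{thsplit}:}
Let $C^i_I$ be $B^i$ if $i\in I$, and $A^i$ otherwise. The cobordism $(C^1_I\otimes\dots\otimes C^k_I)\circ E$ is $M_I$ minus a ball. The functor $\tilde Z$ takes tensor products to disjoint unions and composition to $\langle\,,\rangle$, and it is $Z_{LMO}$ in genus zero \cite{chm}, \cite[Section 2]{mas}. So Theorem~\ref{thmain} gives
\[
Z(M_I)=\Big\langle\tilde Z(E),\prod_i\tilde Z(C^i_I)\Big\rangle .
\]
Take the alternating sum over $I$, and then the part of order $2n$.
\eop

\section{Vanishing of the anomaly}\label{secanom}

\subsection{Faces}\label{subfaces}

We recall the usual cancellations in the Stokes formula \cite[Chapter 9]{book}. Consider a face where a set $A$ of at least two vertices of $\Gamma$ collapses. Let $\Gamma_A$ be the graph made of $A$ and of the edges with both ends in $A$. Suppose that the edges of $\Gamma_A$ all carry the same $2$-form of their direction, which is odd under the antipodal map and has integral one on $S^2$. The first of the following cases that applies describes the face.
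\begin{enumerate}
\item[(a)] The set $A$ consists of two consecutive univalent vertices that are not joined, or $\Gamma_A$ is a single edge with a trivalent end. These faces cancel in threes, by STU and IHX.
\item[(b)] The graph $\Gamma_A$ is disconnected, or some trivalent vertex has valence one in $\Gamma_A$. We can translate a component of $\Gamma_A$ (along the support, if it meets it), or slide that vertex along its edge, without changing any edge direction. The integrand vanishes.
\item[(c)] Some trivalent vertex $x$ has valence two in $\Gamma_A$, with neighbours $a$ and $b$. The involution $x\mapsto a+b-x$ preserves the integrand and reverses the orientation. The integral vanishes.
\item[(d)] The graph $\Gamma_A$ is a whole component of $\Gamma$.
\end{enumerate}
The arguments in (a)--(c) move neither the point of collapse nor the vertices outside $A$. They also keep the direction of the support fixed.

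\begin{lemma}\label{lemflex}
Let $\Omega$ be a closed $2$-form on $S^2\times S^2$ that is odd under the antipodal map of the second factor and has integral one on that factor. In degree $n\geq2$, Formula~\eqref{eqalpha} remains valid with $(v,p_e)^*\Omega$ in the place of $p_e^*\omega_{S^2}$.
\end{lemma}
\bp
Regard $\omega_{S^2}$ as a form on the second factor. It is cohomologous to $\Omega$, so $\Omega=\omega_{S^2}+d\eta$ with $\eta$ odd. Put the closed form $\omega_{S^2}+d(t\eta)$ on every edge, and apply the Stokes formula on the product of $[0,1]$ with the compactification of $Q(\Gamma)$. The faces of this compactification are collapses of proper subsets $A$. As $\Gamma$ is connected, case (d) does not occur. The cancellations (a)--(c) apply, because they fix $t$ and $v$.

One more case has to be checked. When an edge between a univalent and a trivalent vertex collapses, the other two diagrams of the STU relation may be disconnected, and thus absent from the sum. The collapsed graph is then the union of two pieces that meet only at the point of collapse. Dilating one piece about this point changes neither $v$ nor any edge direction. So the integrand vanishes on this face.
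\eop

\subsection{Gaussian Thom forms}

Let ${\cal V}$ be an oriented Euclidean bundle of even rank, with a metric connection $\nabla$ of curvature $\CR$. Let $w_a$ be the fibre coordinates in an oriented orthonormal frame, and let $\psi_a$ be odd variables. Up to a constant, the Mathai-Quillen form ${\cal U}({\cal V})$ is the coefficient of the product of all the $\psi_a$ in
\[
\exp\Big(-\frac12|w|^2+\sum_a\nabla w_a\,\psi_a-\frac12\sum_{a,b}\CR_{ab}\psi_a\psi_b\Big).
\]
It is closed, has fibre integral one, and is multiplicative under direct sums of bundles with connection \cite{mq}.

\begin{lemma}\label{lemmq}
Let ${\cal V}={\cal V}_1\oplus{\cal V}_2$ be an orthogonal splitting into oriented subbundles of even rank, not necessarily parallel. The integral of ${\cal U}({\cal V})$ along the fibres of ${\cal V}_1$ is a constant multiple of the Pfaffian of the curvature of the projected connection on ${\cal V}_2$.
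\end{lemma}
\bp
On ${\cal V}_1$, we have $\nabla w=\nabla^1w+Sw$, where $\nabla^1$ is the projected connection and $S$ is a $1$-form with values in $\mathrm{Hom}({\cal V}_1,{\cal V}_2)$. The term of top degree along the fibre contains all the $\nabla^1w_a$, and so it uses all the $\psi_a$ of ${\cal V}_1$. Let $\CR_{22}$ be the block of $\CR$ on ${\cal V}_2$. With $a,b$ running over a frame of ${\cal V}_2$, what remains is
\[
\int e^{-|w|^2/2}\exp\Big(\sum_a(Sw)_a\psi_a-\frac12\sum_{a,b}(\CR_{22})_{ab}\psi_a\psi_b\Big)dw .
\]
This Gaussian integral is a constant times $\exp\big(-\frac12\sum(\CR_{22}+S\wedge S^t)_{ab}\psi_a\psi_b\big)$. By the Gauss equation, $\CR_{22}+S\wedge S^t$ is the curvature of ${\cal V}_2$.
\eop

\subsection{Proof of Theorem~\ref{thanom}}

Let $\TT$ be the tangent bundle of $S^2$, with fibres $v^\perp$, regarded as a Hermitian line bundle with its Levi-Civita connection. For $(v,p)\in S^2\times S^2$ with $p\cdot v\neq0$, set $w(v,p)=p/(p\cdot v)-v\in\TT_v$. Define
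\[
\Omega=\frac12\,\mathrm{sign}(p\cdot v)\,w^*{\cal U}(\TT).
\]
By Gaussian decay, $\Omega$ extends smoothly by zero over $\{p\cdot v=0\}$. It satisfies the hypotheses of Lemma~\ref{lemflex}. We show that, with this form, the integral of each diagram $\Gamma$ of degree $n\geq2$ is zero.

Let ${\cal E}$ be the set of edges of $\Gamma$, and let ${\cal T}$ be its set of trivalent vertices. Then $\sharp{\cal E}-\sharp{\cal T}=n$. Write the position of a vertex $a$ as $t_av+z_a$ with $z_a\in\TT_v$, so that $z_a=0$ if $a$ is univalent. Remove the null set where two heights $t_a$ coincide, and normalise by $\sum t_a=0$ and $\sum t_a^2=1$. Then $t$ ranges over an open subset ${\cal O}$ of a sphere, and $Q(\Gamma)$ becomes the bundle $\TT\otimes\RR^{\cal T}$ over $S^2\times{\cal O}$. For an edge $e$ from $a$ to $b$,
\[
w(v,p_e)=\frac{z_b-z_a}{t_b-t_a}.
\]

Let $\delta:\RR^{\cal T}\to\RR^{\cal E}$ be the coboundary map. It is injective, because $\Gamma$ is connected and has a univalent vertex. Let $\Delta_t$ be the diagonal matrix of the differences $t_b-t_a$, and set
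\[
V_t=\Delta_t^{-1}\,\mathrm{Im}\,\delta,\qquad V_t^\perp=\Delta_t\ker\delta^t .
\]
The maps $w(v,p_e)$ identify $\TT\otimes\RR^{\cal T}$ with the subbundle $\TT\otimes V$ of $\TT\otimes\RR^{\cal E}$. Up to a locally constant factor, the integrand is the restriction of ${\cal U}(\TT\otimes\RR^{\cal E})$ to this subbundle. It is absolutely integrable, since it is smooth on the compactification. By Lemma~\ref{lemmq}, its fibre integral is a multiple of the top Chern form of $\TT\otimes V^\perp$, that is, of
\begin{equation}\label{eqdet}
\det\big(\CR_\TT\,\mathrm{Id}+\CR_\perp\big).
\end{equation}
Here $\CR_\TT$ is the curvature of $\TT$, and $\CR_\perp$ is the curvature of the rank $n$ subbundle $V^\perp$ of the trivial bundle $\RR^{\cal E}$.

Let $\Pi$ be the orthogonal projection onto $V^\perp$, and set $\vartheta=d\Delta\,\Delta^{-1}$. This is a diagonal matrix of $1$-forms, so $\vartheta\wedge\vartheta=0$. Since $\ker\delta^t$ is a fixed subspace, the second fundamental form of $V^\perp$ is $(1-\Pi)\vartheta\Pi$. Therefore
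\[
\CR_\perp=\Pi\vartheta(1-\Pi)\vartheta\Pi=-(\Pi\vartheta\Pi)^2 .
\]
The trace of a positive even power of a matrix of $1$-forms is zero. So $\mathrm{tr}\,\CR_\perp^j=0$ for all $j\geq1$. By Newton's identities, \eqref{eqdet} equals $\CR_\TT^n$. This is the pull-back of a $2n$-form on $S^2$, and it vanishes for $n\geq2$.

The second assertion of Theorem~\ref{thanom} now follows from Theorem~\ref{thpoi}.
\eop

\section{Preliminaries to the surgery formula}\label{secprel}

\subsection{Functionals}

Let $X$ be $C_1(M)$ or an open solid torus. A {\em current} on $X^r$ is a continuous linear form on the space of all smooth forms. In particular, it has compact support. We write $\psi\times\psi'$ for the exterior product of forms on two factors, and we use the conventions
\[
\partial T(\psi)=T(d\psi),\quad (T\llcorner H)(\psi)=T(H\wedge\psi),\quad (T\times T')(\psi\times\psi')=T(\psi)T'(\psi').
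\]

A form on $C_1(M)^r$ is a {\em test form} if, for each $j$, its restriction to the face $\{x_j\in\partial C_1(M)=S^2\}$ is divisible by the pull-back of $\omega_{S^2}$ by $x_j$. Test forms are stable under $d$. On $C_1(M)^r$, we identify two currents that agree on test forms.

A {\em functional} is a tame series of terms $T\otimes\Gamma$, where $\Gamma$ is a diagram with $r$ numbered legs and $T$ is a current on $X^r$. Permuting the legs and the factors of $X^r$ simultaneously multiplies a term by the sign of the permutation. The {\em ghost degree} of $T\otimes\Gamma$ is $r-\dim T$. The product
\[
(T\otimes\Gamma)(T'\otimes\Gamma')=(-1)^{r\dim T'}(T\times T')\otimes(\Gamma\sqcup\Gamma')
\]
is graded commutative for this degree, and $\partial$ is a derivation of ghost degree one. Let $\varepsilon$ denote the projection onto the terms without legs.

Let $H$ be a smooth antisymmetric form on $X^2$, which is a test form if $X=C_1(M)$. Define
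\[
C_H(T\otimes\Gamma)=\sum_{i<j}(-1)^{i+j}\,(\pi_{ij})_*\big(T\llcorner p_{ij}^*H\big)\otimes\Gamma_{ij}.
\]
Here $p_{ij}$ records the points $i$ and $j$, $\pi_{ij}$ forgets them, and $\Gamma_{ij}$ is obtained by gluing the legs $i$ and $j$. The $C_H$ are second order differential operators. They preserve the order and commute with each other in the graded sense. For a $2$-form $G$, the Leibniz rule gives $\partial C_G-C_G\partial=-C_{dG}$, and hence
\begin{equation}\label{eqconj}
\partial\,e^{C_G}=e^{C_G}(\partial-C_{dG}).
\end{equation}

\subsection{The master equation}

A {\em parametrix} is a form $P=\omega-G$ on $C_2(M)$, where $\omega$ is fundamental and $G$ is an antisymmetric test $2$-form on $C_1(M)^2$. Thus $dP=-dG$ is a test form. Note that $G$ restricts to zero on the diagonal, by antisymmetry.

Let $\Gamma$ be a diagram with support $L$ and $r$ legs, without struts or loops. Suppose that it has $v$ vertices, $t$ of them trivalent, and $e$ edges that join two vertices. Order the vertices, which orients $C(L;\Gamma)$. Orient these $e$ edges, and number the legs. List the half-edges vertex by vertex, according to the vertex orientations. Let $\epsilon_\Gamma$ be the sign of the permutation that lists them instead edge by edge, with the legs at the end. Let $\lambda:C(L;\Gamma)\to C_1(M)^r$ record the vertices that carry the legs. Set
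\[
\Phi[P,L]=\sum_\Gamma\frac{(-1)^{v(v-1)/2+t+e}\,\epsilon_\Gamma}{\Aut(\Gamma)}\;\lambda_*\Big([C(L;\Gamma)]\llcorner\bigwedge p_{\rm edge}^*P\Big)\otimes\Gamma,
\]
where the sum is over isomorphism classes of diagrams with unnumbered legs. Each term is independent of the choices and has ghost degree zero.

If $r=0$, then $v=2n$ and $e-t=n$, so the sign reduces to $\epsilon_\Gamma$. This is the orientation convention of \cite{lesconst,book}. The extra sign makes the terms multiplicative under disjoint union, and makes gluing the legs $i<j$ contribute $(-1)^{i+j}$. Thus $\Phi[P]=\Phi[P,\emptyset]$ is the exponential of its connected part. Expanding $P+G$ on every edge gives
\begin{equation}\label{eqexpand}
e^{C_G}\Phi[P,L]=\Phi[\omega,L],\qquad\varepsilon\,e^{C_G}\Phi[P,L]=Z(\omega;L).
\end{equation}

\begin{lemma}\label{lemqme}
For every parametrix $P$, we have $(\partial+C_{dP})\Phi[P,L]=0$.
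\end{lemma}
\bp
By \eqref{eqconj} and \eqref{eqexpand}, it suffices to prove $\partial\Phi[\omega,L]=0$. Evaluate it on a test form $\psi$. As $\omega$ is closed, we get a sum of integrals over the faces of the $C(L;\Gamma)$.

On a collapse face, $\lambda^*\psi$ depends only on the point of collapse and on the other vertices. The sign $(-1)^{v(v-1)/2+t+e}$ is the same for the three diagrams of an STU or IHX relation. So the cancellations (a)--(c) of Subsection~\ref{subfaces} apply without change. In case (d), $\Gamma_A$ is a component without legs. The product of its edge forms has degree $\dim C(L;\Gamma_A)$ and is pulled back from a face of $C(L;\Gamma_A)$. So it vanishes.

On the remaining faces, a set $A$ of trivalent vertices goes to infinity. The limit configurations of $A$ form a factor of dimension $3\sharp A-1$. Every edge and every leg that meets $A$ contributes degree at least two along this factor. For legs, this is the definition of a test form. There are at least $3\sharp A/2$ such edges and legs, so the integrand vanishes.
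\eop

\section{Simultaneous normalization of the forms}\label{secforms}

\subsection{The model solid torus}

Let $U=\RR^2\times\RR/\ZZ$, with coordinates $(z,t)$, its flat metric, and its constant parallelisation $\tau_U$. Set $U_R=\{|z|<R\}$. Let $\gamma$ be the core, let $l=\{(1,0)\}\times\RR/\ZZ$, and let $m$ be the unit meridian, oriented to link $\gamma$ positively. Fix a smooth function $\zeta$, equal to one near $0$ and supported in $[0,1/4)$. Set
\[
P_U(x,y)=\zeta(|y-x|)\;p^*\omega_{S^2},\qquad p(x,y)=\frac{y-x}{|y-x|}.
\]
Then $K=dP_U$ is smooth on $U^2$.

Let $J$ be an even link, and let $L$ be disjoint from $J$. For a large number $R$, choose disjoint oriented embeddings of $U_{R+2}$ into $\RR^3\setminus L$, such that the $i$-th one maps $\gamma$ to $J_i$ and $l$ to the parallel of $J_i^-$. We call their images {\em tubes}. The surgery curve is $l+m$ in each tube. The constructions below made in $U$ are independent of $J$, $L$ and $R$.

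\begin{lemma}\label{lemsetup}
There exist a parallelisation $\tau$ of $\RR^3$ that equals $\tau_U$ on the tubes and satisfies $p_1(\tau)=0$, a fundamental form $\omega$ for $\tau$, and a parametrix $P=\omega-G$, with the following property. Whenever one of the two points lies in a tube $U_R$, the form $P$ equals $P_U$, extended by zero outside that tube $U_{R+1}$.
\end{lemma}
\bp
Along a framed knot in $\RR^3$, the frame given by the tangent and the framing is homotopic to the constant frame exactly when the framing is odd. The framings of $J^-$ are odd. So $\tau_U$ extends to a parallelisation $\tau$ homotopic to the standard one.

Take any fundamental form $\omega$. Over the tubes, near the blown-up diagonal, $\omega-P_U$ is closed and restricts to zero on the boundary. Radial integration gives an antisymmetric primitive $\eta$ that vanishes along the boundary. Subtract from $\omega$ the differential of a symmetric cut-off of $\eta$. We may thus assume that $\omega=P_U$ near the diagonal over the closures of the tubes $U_{R+1}$.

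Let $\varphi$ be a function equal to one on the tubes $U_R$ and supported in the tubes $U_{R+1}$. Set
\[
G=\big(1-(1-\varphi(x))(1-\varphi(y))\big)(\omega-P_U).
\]
This form is smooth on $C_1(S^3)^2$ and antisymmetric. It restricts to $\varphi(x)\omega_{S^2}(y)$ on the face where $y$ is at infinity, so it is a test form.
\eop

We also write $K$ for $dP$. The pull-backs of $P_U$ and $K$ vanish when both points lie in the flat annulus between $\gamma$ and $l$, because $p$ then takes its values in a great circle. Since $dG=-K$, it follows that
\begin{equation}\label{eqself}
\int_{J_i\times J_j}G=\Lambda_{ij},\qquad\int_{J_i^2\setminus\mathrm{diag}}\omega=\Lambda_{ii}.
\end{equation}

\subsection{A deformation of the differential}

For a form $a$ on $U$, let $u(a)$ be the integral over $\gamma$ of its part of degree one. Define a closed $2$-form $\theta$, supported in $U_{1/4}$, by
\[
T(\theta)=([\gamma]\times T)(K)\quad\text{for all $2$-currents $T$}.
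\]
Let $u_i$ and $\theta_i$ be the copies of $u$ and $\theta$ in the $i$-th tube. Define $1$-forms $\mu_i$ on $C_1(S^3)$ by $T(\mu_i)=([J_i]\times T)(G)$. They restrict to zero on $\partial C_1(S^3)$, and
\[
d\mu_i=\theta_i,\qquad u_j(\mu_i)=\Lambda_{ij}.
\]
The integral of $\mu_i$ over the $i$-th meridian is a linking number, equal to one. Hence $\theta$ has integral one on a meridian disk. Let $\mu_0$ be a primitive of $\theta$ on $U$ with $u(\mu_0)=0$. As $\theta$ vanishes on the flat annulus,
\begin{equation}\label{eqperiods}
\int_m\mu_0=1,\qquad\int_l\mu_0=0 .
\end{equation}

For a scalar $s$, define
\[
d_sa=da-s\,u(a)\theta\ \text{ on }U,\qquad d_sa=da-s\sum_iu_i(a)\theta_i\ \text{ on }C_1(S^3).
\]
Then $d_s^2=0$. Extend $d_s$ to forms on products as the tensor product differential. Here and below, we use $\Omega^*(X^r)=\Omega^*(X)^{\hat\otimes r}$. On $U$, the automorphism $\Psi(a)=a+s\,u(a)\mu_0$ satisfies
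\begin{equation}\label{eqpsi}
d_s\Psi=\Psi d,\qquad u\Psi=u .
\end{equation}
When $1-s\Lambda$ is invertible, set
\[
c(s)=s(1-s\Lambda)^{-1},\qquad G_s=G+\sum_{i,j}c(s)_{ij}\,\mu_i\times\mu_j .
\]
This is an antisymmetric test form. It is defined for $s=-1$, and $c(-1)=-(1+\Lambda)^{-1}$.

\begin{lemma}\label{lemGs}
We have $d_sG_s=-K$. On $U^2$, we have $d_sK=0$.
\end{lemma}
\bp
Set $\beta=\sum_i(\theta_i\times\mu_i-\mu_i\times\theta_i)$. Then $d_sG=dG-s\beta$. Moreover, $d_s\mu_i=\sum_j(1-s\Lambda)_{ij}\theta_j$, so $d_s$ maps the second term of $G_s$ to $s\beta$. Finally, $d_sK$ is antisymmetric and is a multiple of the symmetric form $\theta\times\theta$. So it is zero.
\eop

\subsection{The forms after surgery}

Let $U'$ be obtained from $U$ by replacing $U_1$ with a solid torus whose meridian is $l+m$. For $R>1$, let $U'_R$ be the part of $U'$ that replaces $U_R$. The next lemma is the reason for introducing $d_s$: for $s=-1$, it is the differential of the surgered manifold.

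\begin{lemma}\label{lemphi}
There is a continuous linear map $\phi:\Omega^*(U)\to\Omega^*(U')$ of degree zero such that
\[
d\phi=\phi\,d_{-1},\qquad\phi(1)=1 .
\]
Moreover, $\phi(a)=a$ outside $U'_3$, and $\phi(a)|_{U'_4}$ depends only on $a|_{U_4}$.
\end{lemma}
\bp
The de Rham complex of $U_4$ retracts onto the span of $1$ and $dt$ by a continuous homotopy. Transport this retraction by $\Psi$, with $s=-1$. We get continuous operators $\pi$ and $h$ on $\Omega^*(U_4)$ such that
\[
1=\pi+d_{-1}h+hd_{-1},\qquad\pi d_{-1}=0,
\]
where $\pi$ projects onto the span of $1$ and $dt-\mu_0$.

The form $dt-\mu_0$ is closed outside $U_{1/4}$. By \eqref{eqperiods}, its period on $l+m$ is zero. So its restriction to $U\setminus U_2$ extends to a closed form on $U'$. Fix such an extension, extend $1$ by $1$, and let $\pi'a$ be the resulting extension of $\pi a$. Let $\rho$ be a function equal to zero on $U'_2$ and to one outside $U'_3$. On $U'_4$, set
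\[
\phi(a)=\pi'a+d(\rho\,ha)+\rho\,hd_{-1}a .
\]
This equals $a$ outside $U'_3$, so we extend it by $a$. On $U'_4$, both $d\phi(a)$ and $\phi(d_{-1}a)$ equal $d(\rho\,hd_{-1}a)$.
\eop

\begin{lemma}\label{lemPprime}
There exist a parallelisation $\tau_{U'}$ of $U'$ equal to $\tau_U$ outside $U'_2$, a number $R_0\geq5$, and an antisymmetric $2$-form $P_{U'}$ on the blow-up of $U'\times U'$ along the diagonal, such that:
\begin{enumerate}
\item $P_{U'}$ restricts to $p_{\tau_{U'}}^*\omega_{S^2}$ on the boundary;
\item $P_{U'}=P_U$ when one of the two points is outside $U'_{R_0}$;
\item $dP_{U'}=(\phi\otimes\phi)K$.
\end{enumerate}
\end{lemma}
\bp
Along $l+m$, the frame given by the tangent to the curve and the normal to the torus makes one full turn with respect to $\tau_U$. So $\tau_U$ extends over the new meridian disk. It extends over the remaining ball because $\pi_2(SO(3))=0$.

Give $U'$ the metric for which $\tau_{U'}$ is orthonormal. For nearby points, use $\tau_{U'}$ to read the direction of the short geodesic between them at its midpoint. Pull back $\omega_{S^2}$ by this direction, and multiply by a symmetric cut-off that agrees with $\zeta$ when a point is outside $U'_4$. This gives an antisymmetric form $P_0$ that satisfies the first two conditions and is closed near the boundary.

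The form $(\phi\otimes\phi)K-dP_0$ is smooth on $U'\times U'$ and antisymmetric. It is closed by Lemmas~\ref{lemGs} and~\ref{lemphi}. It vanishes when a point is outside $U'_5$, so it has compact support. Now
\[
H^3_c(U'\times U';\RR)\cong H_3(S^1\times S^1;\RR)=0 .
\]
So this form has a compactly supported primitive $\varrho$, which we may take antisymmetric. Then $\varrho$ restricts to zero on the diagonal. Set $P_{U'}=P_0+\varrho$.
\eop

Assume $R>R_0+2$, and set $M'=S^3_J$. Apply $\phi$ in each tube and the identity elsewhere. This gives a map $\phi:\Omega^*(C_1(S^3))\to\Omega^*(C_1(M'))$ with $d\phi=\phi d_{-1}$, whose tensor powers preserve test forms. Let $\tau'$ and $P'$ be obtained from $\tau$ and $P$ by inserting $\tau_{U'}$ and $P_{U'}$ in each tube. Set
\[
G'=(\phi\otimes\phi)G_{-1},\qquad\omega'=P'+G' .
\]

\begin{lemma}\label{lemomega}
The form $\omega'$ is fundamental for $\tau'$, and $dP'=(\phi\otimes\phi)K$. For each component $L_j$ of $L$, the number $\mathrm{lk}(L_j,L_j^\parallel)-I_j$ is the same for $(S^3,\omega)$ and for $(M',\omega')$. Finally, there are integers $a$ and $b=\pm3$, independent of $J$, such that
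\[
p_1(\tau')=ak+b\,\sigma(J).
\]
\end{lemma}
\bp
The formula for $dP'$ follows from Lemma~\ref{lemPprime} and from the locality of $\phi$. By Lemma~\ref{lemGs}, $dG'=-(\phi\otimes\phi)K$. So $\omega'$ is closed. It is antisymmetric.

On the blown-up diagonal, $G'$ restricts to zero and $P'$ has the required value. Where only $y$ is at infinity, $G_{-1}$ restricts to $\varphi(x)\omega_{S^2}(y)$. Since $\phi(1)=1$, the function $\phi(\varphi)$ is $\varphi$ extended by one in the new solid tori. So $\omega'$ restricts to $\omega_{S^2}(y)$ there. When both points are outside the tubes,
\[
\omega'=\omega+\sum_{i,j}c(-1)_{ij}\,\mu_i\times\mu_j .
\]
This gives the required value when both points are at infinity. It also shows that $\mathrm{lk}(L_j,L_j^\parallel)$ and $I_j$ change by the same amount, because the $\mu_i$ are closed near $L$.

The integer $p_1(\tau')-p_1(\tau)$ is the relative Pontryagin number of a cobordism of signature zero, trivialised on its boundary by $\tau$ and $\tau'$ \cite{lesconst}. On the trace of the surgery, the trivialisation extends as a product away from the $k$ handles. Each handle contributes the same obstruction $a$, which depends only on $\tau_U$ and $\tau_{U'}$. The trace has signature $\sigma(J)$. Cancelling this signature by copies of $\pm\mathbb CP^2$ adds $b\,\sigma(J)$.
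\eop

\section{Proof of the surgery formula}\label{secobs}

We show that the surgery can be replaced by an observable in each tube. We then show that this observable is cohomologous to one obtained from diagrams on the core.

\subsection{Observables}

An {\em observable} is a functional on $U$ whose diagrams have empty support. We use $u$ as a colour: a diagram $\Gamma$ with $r$ legs coloured $u$ stands for
\[
(-1)^{r(r-1)/2}\,[\gamma]^{\times r}\otimes\Gamma .
\]
Such legs are even, and this notation respects products. Set $q=u^2/2$. On $C_1(S^3)$, let $q$ be the sum of the copies $q_i$ of this observable.

For a functional $O$ of even ghost degree, let $\{O,O'\}$ be the part of $C_K(OO')$ in which a leg of $O$ is glued to a leg of $O'$. Let $\partial_s$ be the transpose of $d_s$. Then
\[
\partial_s=\partial+s\{q,\cdot\}.
\]
Indeed, on a leg that carries a current $T$, the definitions show that $\{q,\cdot\}$ produces the current $a\mapsto-u(a)T(\theta)$. Both sides act leg by leg with the Koszul signs. Also $\partial q=0$, and $C_Kq=\{q,q\}=0$ because $K$ has degree three. So, for a formal variable $s$,
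\begin{equation}\label{eqDs}
e^{-sq}(\partial+C_K)e^{sq}=\partial_s+C_K .
\end{equation}
Both sides are polynomial in $s$. In particular, $(\partial_s+C_K)^2=0$ for every $s$.

Let ${\cal I}$ be the sum of the connected terms with at least one leg in the formula for $\Phi[P_U]$. Its currents do not have compact support. However, the points in a term of order $N$ lie within distance $N$ of one another. So the following formula defines an operator on observables:
\[
Q_sO=(\partial_s+C_K)O+\{{\cal I},O\}+s\{q,{\cal I}\}\,O .
\]
Its last two terms raise the order. For a functional $O$ on $C_1(S^3)$, set
\[
\EE_s(O)=\varepsilon\,e^{C_{G_s}}\big(\Phi[P,L]\,O\big).
\]

From now on, $\equiv$ denotes equality up to a fixed order $N$, for $R$ large enough. We write $O^{(i)}$ for the copy of an observable $O$ in the $i$-th tube. Up to order $N$, this makes sense for large $R$.

\begin{lemma}\label{lemQ}
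For observables $O_1,\dots,O_k$, we have, with the Koszul signs,
\begin{equation}\label{eqlocal}
(\partial_s+C_K)\Big(\Phi[P,L]\prod_iO_i^{(i)}\Big)\equiv\Phi[P,L]\sum_i\pm\,O_1^{(1)}\cdots(Q_sO_i)^{(i)}\cdots O_k^{(k)} .
\end{equation}
Moreover, $Q_s^2=0$. If all the $O_i$ are $Q_s$-closed and one of them is $Q_s$-exact, then $\EE_s(\prod_iO_i^{(i)})\equiv0$.
\end{lemma}
\bp
By Lemma~\ref{lemqme}, $(\partial_s+C_K)\Phi[P,L]=s\{q,\Phi[P,L]\}$. For large $R$, the form $K$ cannot join a leg of $O_i^{(i)}$ or of $q_i$ to another tube. Nor can it join such a leg to a component of order at most $N$ that meets $L$. The other components of order at most $N$ to which it can be joined lie in the $i$-th tube, where $P=P_U$. The Leibniz rule now gives \eqref{eqlocal}.

Apply \eqref{eqlocal} twice, with $J$ the $2$-framed unknot and $L$ empty. As $\Phi[P]$ is invertible and $N$ is arbitrary, we get $Q_s^2=0$.

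The identity \eqref{eqconj} holds with $d_s$ and $\partial_s$ in the place of $d$ and $\partial$. By Lemma~\ref{lemGs}, it gives
\[
e^{C_{G_s}}(\partial_s+C_K)=\partial_s\,e^{C_{G_s}} .
\]
Since $\varepsilon\,\partial_s=0$, the last assertion follows from \eqref{eqlocal}.
\eop

\subsection{The observable of the surgery}

Let $\phi^*$ be the transpose of the tensor powers of $\phi$. It maps functionals on $U'$ to functionals on $U$, and functionals on $C_1(M')$ to functionals on $C_1(S^3)$. It respects products.

In the connected part of the formula for $\Phi[P_U]$, including the terms without legs, keep only the configurations that have a vertex in $U_{R_0}$. This gives an observable ${\cal I}^\circ$. Define ${\cal I}'^\circ$ in the same way from $P_{U'}$ and $U'_{R_0}$. Set
\[
{\cal S}=\exp\big(\phi^*{\cal I}'^\circ-{\cal I}^\circ\big).
\]
This is an observable of ghost degree zero, whose part of order zero is $1$.

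\begin{lemma}\label{lemS}
We have $Q_{-1}{\cal S}=0$ and $Z(\omega';L)\equiv\EE_{-1}\big(\prod_i{\cal S}^{(i)}\big)$.
\end{lemma}
\bp
Consider a connected configuration of order at most $N$. If it avoids all the $U'_{R_0}$, then $P'=P$ on its edges, and $\phi^*$ acts on it as the identity. Otherwise, it stays inside one tube and does not meet $L$. Therefore
\[
\phi^*\Phi[P',L]\equiv\Phi[P,L]\prod_i{\cal S}^{(i)} .
\]
The definitions and Lemma~\ref{lemomega} give
\[
\phi^*C_{G'}=C_{G_{-1}}\phi^*,\qquad\phi^*(\partial+C_{dP'})=(\partial_{-1}+C_K)\phi^* .
\]
The first identity and \eqref{eqexpand} give the formula for $Z(\omega';L)$. The second identity, Lemma~\ref{lemqme} for $P'$, and \eqref{eqlocal} for the $2$-framed unknot give $Q_{-1}{\cal S}=0$.
\eop

\subsection{The observables of the core}

Let $W$ be the sum of the terms in the formula for $\Phi[P_U,\gamma]$ all of whose components meet $\gamma$. Cut $\gamma$ at a base point, and apply $\chi^{-1}$ with colour $x$. By the usual shuffle argument, $W$ is group-like for the coproduct that distributes the components between two copies of the interval. The map $\chi$ respects this coproduct. So $\chi^{-1}W$ is the exponential of its connected part.

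In this connected part, the strut $xu$ has coefficient one. The strut $x^2$ has coefficient zero, because $P_U$ vanishes on $\gamma\times\gamma$. Hence
\[
\chi^{-1}W=e^{xu}\,Y_W
\]
with $Y_W$ normalised. For $f\in\CB$ and a formal variable $s$, it follows that
\begin{equation}\label{eqWs}
\big\langle e^{sx^2/2}f(x),\chi^{-1}W\big\rangle_x=e^{sq}\,W_s(f),\qquad
W_s(f)=\big\langle e^{sx^2/2+s\,xu}f(x+u),Y_W\big\rangle_x .
\end{equation}
In each order, $W_s(f)$ has finitely many terms and is polynomial in $s$. So it is an observable of ghost degree zero for every real $s$. If $f$ is homogeneous, then $W_s(f)$ is $f(u)$ plus terms of higher order.

A component that meets $J_i$ and has at most $N$ vertices off $J$ stays in the $i$-th tube. So $\Phi[P,J\cup L]$ equals $\Phi[P,L]\prod_iW^{(i)}$, modulo diagrams with more than $N$ vertices off $J$. The map $\chi^{-1}$ sends such diagrams to series of order greater than $N$. Thus, coefficient by coefficient in $s$,
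\begin{equation}\label{eqWglobal}
\Big\langle\prod_ie^{sx_i^2/2}f(x_i),\ \chi^{-1}\Phi[P,J\cup L]\Big\rangle_x\equiv e^{sq}\,\Phi[P,L]\prod_iW_s(f)^{(i)} .
\end{equation}

\begin{lemma}\label{lemnormal}
Let $s\in\RR$. Every $W_s(f)$ is $Q_s$-closed. Conversely, every $Q_s$-closed observable of ghost degree zero can be written $W_s(f)+Q_sO'$, for some $f\in\CB$ and some observable $O'$.
\end{lemma}
\bp
The pairing on the left-hand side of \eqref{eqWglobal} commutes with $\partial$ and $C_K$. By Lemma~\ref{lemqme}, that side is killed by $\partial+C_K$. Take $J$ to be the $2$-framed unknot, and use \eqref{eqDs} and \eqref{eqlocal}. We get $Q_sW_s(f)=0$ for formal $s$. Being polynomial in $s$ in each order, this identity holds for all real $s$.

Conversely, let $O$ be closed of ghost degree zero. In its part of lowest order $n$, let $O_{n,r}$ be the part with the largest number $r$ of legs. The operator $C_K$ lowers the number of legs, and the last two terms of $Q_s$ raise the order. So $\partial_sO_{n,r}=0$.

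By \eqref{eqpsi}, the complex of currents on $U^r$ with differential $\partial_s$ is isomorphic to the usual one, by an isomorphism that fixes $[\gamma]^{\times r}$. Its homology in dimension $r$ is therefore $H_r(U^r;\RR)=\RR\,[\gamma]^{\times r}$. Tensoring with diagrams and taking coinvariants under the symmetric group are exact operations. Hence
\[
O_{n,r}=f_{n,r}(u)+\partial_sO'_{n,r},
\]
where $f_{n,r}$ and $O'_{n,r}$ have order $n$ and $r$ legs.

Subtract $W_s(f_{n,r})+Q_sO'_{n,r}$ from $O$. The result is closed, and its part of order $n$ has fewer than $r$ legs. After finitely many such steps, the part of order $n$ is zero. Continue with the next order. The resulting series $f=\sum f_{n,r}$ and $O'=\sum O'_{n,r}$ are tame.
\eop

\subsection{Proof of Proposition~\ref{propkey}}

By Lemmas~\ref{lemS} and~\ref{lemnormal}, we can write
\[
{\cal S}=W_{-1}(f)+Q_{-1}O' .
\]
The series $f$ is normalised, because the order zero part of ${\cal S}$ is $1$. It was constructed in $U$, so it depends neither on $J$ nor on $L$. Fix $N$. By Lemmas~\ref{lemS} and~\ref{lemQ},
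\begin{equation}\label{eqstep1}
Z(\omega';L)\equiv\EE_{-1}\Big(\prod_iW_{-1}(f)^{(i)}\Big).
\end{equation}

Now let $s$ be formal. In $\varepsilon\,e^{C_G}(e^{sq}O)$, the struts of $e^{sq}$ are glued into chains. Closed chains are circles and give zero. By \eqref{eqself}, a chain of $p\geq1$ struts that joins two legs of $O$ contributes the form
\[
s^p\sum_{i,j}(\Lambda^{p-1})_{ij}\,\mu_i\times\mu_j .
\]
Summing over $p$ gives $\varepsilon\,e^{C_G}(e^{sq}O)=\varepsilon\,e^{C_{G_s}}O$. Apply $\varepsilon\,e^{C_G}$ to \eqref{eqWglobal} and use \eqref{eqexpand}:
\begin{equation}\label{eqstep2}
\EE_s\Big(\prod_iW_s(f)^{(i)}\Big)\equiv\Big\langle\prod_ie^{sx_i^2/2}f(x_i),\ \chi^{-1}Z(\omega;J\cup L)\Big\rangle_x .
\end{equation}

Let ${\cal N}$ be the operator that inserts the corrections of Theorem~\ref{thinv} on the components of $L$. By Lemma~\ref{lemomega}, it is the same for $\omega$ and $\omega'$. We have $p_1(\tau)=0$, and by \eqref{eqself} the components of $J^-$ need no correction. So Theorem~\ref{thanom} gives
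\[
{\cal N}Z(\omega;J\cup L)=Z(S^3,J^-\cup L)=\hat Z(J^-\cup L).
\]
Write $\prod_if(\partial_{x_i})\,T_{J,L}=e^{x\Lambda x/2}\,Y$, with $Y$ tame. The pairing in \eqref{eqstep2} does not depend on the lift from circles to intervals. Summing chains of struts once more, we obtain
\[
{\cal N}\,\EE_s\Big(\prod_iW_s(f)^{(i)}\Big)\equiv\big\langle e^{s\sum x_i^2/2},\ e^{x\Lambda x/2}Y\big\rangle_x=\big\langle e^{x\,c(s)\,x/2},Y\big\rangle_x .
\]
In each order, the first and the last expressions are polynomials in $s$ and in the entries of $c(s)$. They are therefore rational functions of $s$, regular at $0$ and at $-1$. They have the same Taylor series at $0$, so they agree at $-1$. With \eqref{eqstep1} and $c(-1)=-(1+\Lambda)^{-1}$, this gives
\[
{\cal N}Z(\omega';L)\equiv\int e^{x(1+\Lambda)x/2}\,Y\,dx=\int\prod_i\Big(e^{x_i^2/2}f(\partial_{x_i})\Big)T_{J,L}\,dx .
\]
By Lemma~\ref{lemparts}, the right-hand side is $\CG_{F_1}(J,L)$, for a normalised $F_1$ that depends only on $f$. Theorem~\ref{thinv} and Lemma~\ref{lemomega} now give
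\[
Z(S^3_J,L)\equiv\exp\Big(\frac{ak+b\,\sigma(J)}4\,\xi\Big)\,\CG_{F_1}(J,L).
\]
Neither side depends on $R$, and $N$ is arbitrary. So the two sides are equal. The proposition follows, with $F=e^{a\xi/4}F_1$ and $\kappa=e^{b\xi/4}$. This completes the proofs of Theorems~\ref{thsplit} and~\ref{thmain}.
\eop

\begin{remark}
The equality $\kappa=\kappa_0$ of Section~\ref{secsketch} also determines the framing anomaly $\xi$. Let $\Theta$ be the theta graph. By \cite{bl}, $Z_-/Z_+=\exp(\Theta/8)$. As $b=\pm3$, we get $\xi=\pm\Theta/12$. This agrees with the value $\xi_1=-\Theta/12$ computed in \cite{lesconst}, which we have not used. It also shows that $\xi_n=0$ for $n\geq2$, in accordance with \cite{kw}.
\end{remark}

\begin{thebibliography}{CHM}

\bibitem[BG]{bg} P.-H. Balduf, D. Gaiotto, {\em Combinatorial proof of a non-renormalization theorem}, arXiv:2408.03192.

\bibitem[BH]{bh} P.-H. Balduf, S. Hu, {\em The topological form is the Pfaffian form}, arXiv:2503.09558.

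\bibitem[BGRT]{aar} D. Bar-Natan, S. Garoufalidis, L. Rozansky, D. Thurston, {\em The \AA rhus integral of rational homology 3-spheres I, II, III}, Selecta Math. 8 (2002), 315--339 and 341--371; 10 (2004), 305--324.

\bibitem[BL]{bl} D. Bar-Natan, R. Lawrence, {\em A rational surgery formula for the LMO invariant}, Israel J. Math. 140 (2004), 29--60.

\bibitem[BiL]{bil} J.-M. Bismut, J. Lott, {\em Flat vector bundles, direct images and higher real analytic torsion}, J. Amer. Math. Soc. 8 (1995), 291--363.

\bibitem[CM]{cm} A. Cattaneo, P. Mnev, {\em Remarks on Chern-Simons invariants}, arXiv:0811.2045.

\bibitem[CHM]{chm} D. Cheptea, K. Habiro, G. Massuyeau, {\em A functorial LMO invariant for Lagrangian cobordisms}, Geom. Topol. 12 (2008), 1091--1170.

\bibitem[C]{cos} K. Costello, {\em Renormalization and effective field theory}, Amer. Math. Soc., 2011.

\bibitem[CFG]{cfg} K. Costello, J. Francis, O. Gwilliam, {\em Chern-Simons factorization algebras and knot polynomials}, arXiv:2602.12412.

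\bibitem[CG]{cg} K. Costello, O. Gwilliam, {\em Factorization algebras in quantum field theory}, Vol. 2, Cambridge Univ. Press, 2021.

\bibitem[I]{iac} V. Iacovino, {\em Master equation and perturbative Chern-Simons theory}, arXiv:0811.2181.

\bibitem[Ka]{kap} S. Kaplan, {\em Constructing framed 4-manifolds with given almost framed boundaries}, Trans. Amer. Math. Soc. 254 (1979), 237--263.

\bibitem[KW]{kw} A. Khoroshkin, T. Willwacher, {\em Real models for the framed little $n$-disks operads}, arXiv:1705.08108.

\bibitem[KT]{kt} G. Kuperberg, D. Thurston, {\em Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem[LMO]{lmo} T. Le, J. Murakami, T. Ohtsuki, {\em On a universal perturbative invariant of 3-manifolds}, Topology 37 (1998), 539--574.

\bibitem[L1]{lesuniq} C. Lescop, {\em About the uniqueness of the Kontsevich integral}, J. Knot Theory Ramifications 11 (2002), 759--780; arXiv:math/0004094. See also {\em On configuration space integrals for links}, arXiv:math/0211062, Theorems 6.1 and 6.2.

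\bibitem[L2]{lesconst} C. Lescop, {\em On the Kontsevich-Kuperberg-Thurston construction of a configuration-space invariant for rational homology 3-spheres}, arXiv:math/0411088.

\bibitem[L3]{lessplit} C. Lescop, {\em Splitting formulae for the Kontsevich-Kuperberg-Thurston invariant of rational homology 3-spheres}, arXiv:math/0411431.

\bibitem[L4]{book} C. Lescop, {\em Invariants of links and 3-manifolds from graph configurations}, EMS Press, 2024; arXiv:2001.09929.

\bibitem[Ma]{mas} G. Massuyeau, {\em Splitting formulas for the LMO invariant of rational homology three-spheres}, Algebr. Geom. Topol. 14 (2014), 3553--3588.

\bibitem[MQ]{mq} V. Mathai, D. Quillen, {\em Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986), 85--110.

\bibitem[Mo]{mou} D. Moussard, {\em Finite type invariants of rational homology 3-spheres}, Algebr. Geom. Topol. 12 (2012), 2389--2428.

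\bibitem[P]{poi} S. Poirier, {\em The configuration space integral for links in $\RR^3$}, Algebr. Geom. Topol. 2 (2002), 1001--1050; and {\em The configuration space integral for links and tangles in $\RR^3$}, thesis, Grenoble, 2000.

\bibitem[WW]{ww} M. Wang, B. Williams, {\em On the renormalization and quantization of topological-holomorphic field theories}, arXiv:2407.08667.

\end{thebibliography}

\end{document}
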